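\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\irm}{\mathrm i}

\title{On the periodic orbits near an elliptic fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth symplectic map, in any dimension, is smoothly linearizable near a Diophantine elliptic fixed point unless that point is a limit of periodic orbits. No twist condition is needed, and the Diophantine condition is optimal. For arbitrary non-resonant angles, we show that the Birkhoff--Lewis theorem holds as soon as the Birkhoff normal form is not linear. It follows that a Hamiltonian system with finitely many periodic orbits, one of which is elliptic and Diophantine, is never transitive. We also extend Herman's local rigidity theorem for Diophantine pseudo-rotations from the disk to $\CP^n$.
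\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 37J40, 37J12, 37J46.}
\footnotetext{\emph{Key words and phrases}: Elliptic fixed points, Birkhoff--Lewis theorem, Pseudo-rotations.}}

\section{Introduction}

Whether an elliptic fixed point of a symplectic map is surrounded by other periodic orbits is a question that goes back to Poincar\'e and Birkhoff. An irrational rotation has none. The classical results produce them under a twist condition, which says that the nonlinear terms are non-degenerate in every direction. Between these two situations lie all the maps whose nonlinear terms are degenerate or flat. Our aim is to show that, for Diophantine angles, the rotation is the only exception.

Let us fix the setting. Let $n\geq1$, and let $\varphi$ be a $C^\infty$ symplectic map defined near the origin of $\C^n$, such that
\[
\varphi(z)=R_\alpha z+O(|z|^2),\qquad R_\alpha=\mathrm{diag}(e^{\irm\alpha_1},\ldots,e^{\irm\alpha_n}).
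\]
We call $\alpha\in\T^n=(\R/2\pi\Z)^n$ the vector of \emph{angles}. It is \emph{non-resonant} if $e^{\irm m\cdot\alpha}\neq1$ for all $m\in\Z^n\setminus\{0\}$, and \emph{Diophantine} if there are $c,\tau>0$ with
\[
|e^{\irm m\cdot\alpha}-1|\geq c|m|^{-\tau}\quad\text{for all }m\in\Z^n\setminus\{0\}.
\]
Almost every $\alpha$ is Diophantine. We say that the origin is a \emph{limit of periodic orbits} if each of its neighborhoods contains an entire periodic orbit other than $\{0\}$.

The theorem of Birkhoff and Lewis~\cite{BL,Moser77} asserts that the origin is a limit of periodic orbits when the first nonlinear term of the Birkhoff normal form is a non-degenerate quadratic form in the actions. A global version is given in~\cite{CZ}. Versions in which only part of the variables are twisted, under explicit non-degeneracy conditions, appear in~\cite{BBV,BB}.

For $n=1$, the twist condition can be removed. Herman proved that an area-preserving map without other periodic points is smoothly linearizable near a Diophantine elliptic point or invariant curve. His arguments were published by Fayad and Krikorian~\cite{FK}, and the analytic case is due to R\"ussmann~\cite{Russmann}. These proofs depend on the fact that a closed curve separates the plane. In higher dimension, the invariant tori on which such arguments would rest need not be abundant, or even exist~\cite{EFK,FS}, and to our knowledge the corresponding statement was open for every $n\geq2$. Our main result establishes it.

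\begin{maintheorem}\label{thm:A}
Assume that $\alpha$ is Diophantine. Then exactly one of the following holds.
\begin{enumerate}
\item The origin is a limit of periodic orbits of $\varphi$.
\item There is a $C^\infty$ symplectic local diffeomorphism $H$ fixing the origin such that $\varphi\circ H=H\circ R_\alpha$ near the origin.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The dichotomy fails for every non-resonant $\alpha$ that is not Diophantine, see Proposition~\ref{prop:optimal}.
\end{remark}

\begin{remark}
For $n\geq2$, there is no such dichotomy near an invariant Lagrangian torus. Indeed, the symplectic map $(t,I)\mapsto(t+\alpha+(I_1,0,\ldots,0),I)$ of $\T^n\times\R^n$ has no periodic point and is not conjugate to a translation. Accordingly, our proof makes essential use of the coordinate subspaces through the fixed point, and the periodic orbits that it finds may lie close to any of them.
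\end{remark}

Here is the idea of the proof of Theorem~\ref{thm:A}. We assume that there are no periodic orbits near the origin, and we try to linearize $\varphi$ by Newton's method. At each step, the obstruction is the average $f$ of the perturbation, which is a function of the actions. In the plane, one controls such an average by a topological property of the map, following Moser~\cite{Moser62} and Herman. We use instead that the multiples of $\alpha$ fill the torus long before the perturbation has a visible effect. Hence, for any prescribed linear function of the actions, some iterate of $\varphi$ is close to a short-time flow of the sum of $f$ and that function. Since these iterates fix only the origin, the Hessian determinant of $f$ almost vanishes on every face of the positive orthant. The main point is that this forces $f$ to be small, with a power saving. The saving is enough for Newton's method to converge.

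Systems with finitely many periodic orbits can have complicated dynamics. The method of Anosov and Katok~\cite{AK} yields ergodic examples among Finsler geodesic flows and flows on convex energy levels~\cite{Katok}, and among Hamiltonian diffeomorphisms of toric manifolds~\cite{LRS}. We refer to~\cite{GG,CGG} for the constraints that Floer theory imposes on such systems. Theorem~\ref{thm:A} gives an arithmetic obstruction to these constructions in all dimensions.

\begin{maincorollary}\label{cor:B}
Consider a smooth symplectic diffeomorphism with finitely many periodic orbits, or a smooth Hamiltonian flow with finitely many closed orbits on a compact regular energy level of dimension at least $3$. Assume that one of these orbits is elliptic with Diophantine angles. Then this orbit has a neighborhood filled with invariant tori. In particular, the system is neither topologically transitive nor ergodic.
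\end{maincorollary}

Without any arithmetic condition, the same method shows that the twist condition of Birkhoff and Lewis can be replaced by the weakest possible condition on the Taylor series.

\begin{maintheorem}\label{thm:C}
Assume that $\alpha$ is non-resonant and that the Birkhoff normal form of $\varphi$ is not linear. Then the origin is a limit of periodic orbits.
\end{maintheorem}

Put $\varpi(N)=\min_{0<|m|\leq N}|e^{\irm m\cdot\alpha}-1|$. A non-resonant vector $\alpha$ satisfies the \emph{Brjuno condition} if $\sum_j2^{-j}|\log\varpi(2^j)|<\infty$. Together with a theorem of R\"ussmann, Theorem~\ref{thm:C} gives the following.

\begin{maincorollary}\label{cor:D}
Assume that $\varphi$ is real-analytic and that $\alpha$ satisfies the Brjuno condition. Then either the origin is a limit of periodic orbits, or $\varphi$ is real-analytically conjugate to $R_\alpha$ near the origin.
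\end{maincorollary}

Our last result concerns \emph{pseudo-rotations} of $\CP^n$, that is, Hamiltonian diffeomorphisms with exactly $n+1$ periodic points. The basic example is the rotation
\[
\mathcal R_\alpha\colon[w_0:w_1:\cdots:w_n]\mapsto[w_0:e^{\irm\alpha_1}w_1:\cdots:e^{\irm\alpha_n}w_n]
\]
with $\alpha$ non-resonant. Herman~\cite{Herman} asked whether a smooth pseudo-rotation of the disk with Diophantine rotation number is smoothly conjugate to a rotation, and he proved that this is so for maps close to the rotation, see~\cite{FK}. We prove this local statement in every dimension. Note that a map which is $C^1$-close to $\mathcal R_\alpha$ has exactly one fixed point near each fixed point of $\mathcal R_\alpha$.

\begin{maintheorem}\label{thm:E}
Let $\alpha$ be Diophantine. There are an integer $\ell$ and a $C^\ell$-neighborhood $\mathcal U$ of $\mathcal R_\alpha$ with the following property. If a smooth pseudo-rotation $\varphi\in\mathcal U$ has the same eigenvalues as $\mathcal R_\alpha$ at corresponding fixed points, then $\varphi$ is conjugate to $\mathcal R_\alpha$ by a smooth symplectic diffeomorphism of $\CP^n$.
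\end{maintheorem}

We do not answer Herman's question for pseudo-rotations that are far from a rotation. For those, Theorem~\ref{thm:A} gives the conjugacy only near the Diophantine fixed points.

Section~\ref{sec:prelim} collects standard facts on maps close to a rotation. Section~\ref{sec:aux} contains the estimate of the average. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are proved in Section~\ref{sec:A}, and the remaining statements in Section~\ref{sec:rest}.

\subsection*{Notations}

We write $R=R_\alpha$, and $B_\rho$ for the closed ball of radius $\rho$ in $\C^n$. The \emph{actions} are $I_j=|z_j|^2/2$. The map $I=(I_1,\ldots,I_n)$ sends $B_\rho$ onto the simplex
\[
\Delta_\rho=\{I\in\R^n_{\geq0}:I_1+\cdots+I_n\leq\rho^2/2\}.
\]
The $C^s$ norm of a function on its domain is denoted by $\|\cdot\|_s$. We write $A\lesssim B$ or $A=O(B)$ when $|A|\leq CB$, where $C$ may depend on $n$, on the orders of the norms involved and on the Diophantine constants. All constants are uniform for radii between $1/2$ and $2$. In Section~\ref{sec:aux}, they depend only on $n$.

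\section{Symplectic maps close to a rotation}\label{sec:prelim}

\subsection{Norms and smoothing}

We use the following classical estimates, see~\cite[Appendix~A]{Hormander} and~\cite{Hamilton}. On a ball or a simplex, the norms satisfy the interpolation inequality $\|F\|_s\lesssim\|F\|_0^{1-s/s'}\|F\|_{s'}^{s/s'}$ for $0\leq s\leq s'$. On a ball, there are linear smoothing operators $S_N$, $N\geq1$, such that for $0\leq s\leq s'$,
\begin{equation}\label{eq:smoothing}
\|S_NF\|_{s'}\lesssim N^{s'-s}\|F\|_s,\qquad\|F-S_NF\|_s\lesssim N^{s-s'}\|F\|_{s'}.
\end{equation}
Let $u,w,X$ be vector fields on balls with $C^1$ norms at most $1$, and let $g$ be the time-one map of $X$. Then, for $s\geq1$ and on any ball where the left-hand sides are defined,
\begin{align}
\|(\id+u)\circ(\id+w)-\id\|_s&\lesssim\|u\|_s+\|w\|_s,&\|g-\id\|_s&\lesssim\|X\|_s,\label{eq:tame}\\
\|u\circ(\id+w)-u\|_1&\lesssim\|u\|_2\|w\|_1,&\|g-\id-X\|_1&\lesssim\|X\|_2^2.\label{eq:quadratic}
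\end{align}

\subsection{Hamiltonian vector fields and generating functions}

Let $\Omega$ be the standard symplectic form. The Hamiltonian vector field of a real function $F$ is $X_F=\irm\nabla F$. Thus the time-one map of $X_{v\cdot I}$ is $R_v$ for $v\in\R^n$, and $X_{F\circ R_t}=R_t^{-1}X_F\circ R_t$ for $t\in\T^n$.

\begin{lemma}\label{lem:generating}
Let $\id+u$ be a smooth symplectic map on $B_\rho$.
\begin{enumerate}
\item There is a function $F$ with $\|F\|_s\lesssim\|u\|_s$ for all $s$, and $\|u-X_F\|_1\lesssim\|u\|_1\|u\|_2$. If $u=O(|z|^2)$ at the origin, then $F=O(|z|^3)$.
\item If $\|u\|_1\leq\delta\leq1/4$, then $z\mapsto w=z+u(z)/2$ is an embedding whose image contains $B_{\rho-\delta}$, and there is a smooth function $W$ on $B_{\rho-\delta}$ such that $X_W(w)=u(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity $(\id+u)^*\Omega=\Omega$ reads $d\iota_u\Omega=-u^*\Omega$, and the right-hand side is quadratic in $Du$. Let $P$ be the radial homotopy operator of the Poincar\'e lemma, which is bounded in each $C^s$ norm. Then $\iota_u\Omega=dP\iota_u\Omega-P(u^*\Omega)$. This gives (1) with $F=\pm P\iota_u\Omega$.

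The first assertion of (2) follows from the contraction principle. Regard $u$ as a function of $w$. The maps $w\mapsto w-u/2$ and $w\mapsto w+u/2$ pull $\Omega$ back to the same form. Expanding this equality gives $d\iota_u\Omega=0$, so $u$ is a Hamiltonian vector field in the variable $w$.
\end{proof}

\subsection{Averaging over the torus}

For a function $F$ on $B_\rho$, let $\langle F\rangle=\int_{\T^n}F\circ R_t\,dt$, where $dt$ is the Haar probability measure.

\begin{lemma}[Whitney~\cite{Whitney}]\label{lem:whitney}
If $F$ is smooth, then $\langle F\rangle=f\circ I$ for a smooth function $f$ on $\Delta_\rho$, and $\|f\|_s\lesssim\|F\|_{2s}$.
\end{lemma}

\begin{proof}
The restriction $h$ of $\langle F\rangle$ to $\R^n$ is even in each variable. On such functions, the derivative with respect to $I_j$ is $x_j^{-1}\partial_jh=\int_0^1\partial_j^2h(x_1,\ldots,rx_j,\ldots,x_n)\,dr$, which is again smooth and even in each variable. It remains to iterate this formula.
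\end{proof}

If $\alpha$ is non-resonant, its multiples are dense in $\T^n$. Let $K(\delta)$ be the least $K$ such that $\{\alpha,2\alpha,\ldots,K\alpha\}$ is $\delta$-dense. By translation, any $K(\delta)$ consecutive multiples of $\alpha$ are $\delta$-dense.

\begin{lemma}\label{lem:diophantine}
Let $\alpha$ be Diophantine with exponent $\tau$. Fix an integer $b>\tau+n$, and put $\nu=n+b$.
\begin{enumerate}
\item For every smooth $F$ on $B_\rho$, there is $G$ with $G\circ R-G=F-\langle F\rangle$ and $\|G\|_s\lesssim\|F\|_{s+b}$ for all $s$. If $F=O(|z|^3)$, then $G=O(|z|^3)$.
\item We have $K(\delta)\lesssim\delta^{-\nu}$ for $0<\delta\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F_m=\int e^{-\irm m\cdot t}F\circ R_t\,dt$. Then $F_m\circ R=e^{\irm m\cdot\alpha}F_m$, and integration by parts gives $\|F_m\|_s\lesssim|m|^{-b}\|F\|_{s+b}$. So $G=\sum_{m\neq0}F_m/(e^{\irm m\cdot\alpha}-1)$ satisfies (1).

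Suppose that $\alpha,\ldots,K\alpha$ miss a ball of radius $\delta$. Take $\chi\geq0$ supported in this ball, with $\int\chi\gtrsim\delta^n$ and $\|\chi\|_b\lesssim\delta^{-b}$. Expanding $\chi$ in Fourier series, we get $0=\sum_{k=1}^K\chi(k\alpha)=K\int\chi+O(\delta^{-b})$. This proves (2).
\end{proof}

\subsection{The Birkhoff normal form}\label{sec:BNF}

Let $\alpha$ be non-resonant. Birkhoff's normal form theorem, see~\cite{Moser77}, leaves two possibilities. Either $\varphi$ is formally conjugate to $R$, in which case the normal form is said to be \emph{linear}. Or there are an integer $m\geq2$, a non-zero homogeneous polynomial $P$ of degree $m$ in $n$ variables, and smooth symplectic coordinates in which
\begin{equation}\label{eq:BNF}
R^{-1}\varphi=\id+X_{P\circ I}+O(|z|^{2m}).
\end{equation}
The twist condition requires that $m=2$ and that $P$ be non-degenerate.

\section{Some auxiliary results on degenerate Hessians}\label{sec:aux}

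In this section, $1\leq\rho\leq2$. A smooth function $f$ on $\Delta_\rho$ is called \emph{normalized} if $\|f\|_5\leq1$, $f(0)=0$ and $df(0)=0$. For a non-empty set $S\subset\{1,\ldots,n\}$, we put
\[
\Delta_{\rho,S}=\{I\in\Delta_\rho:I_j=0\text{ for }j\notin S\},\qquad D_Sf=\det(\partial_i\partial_jf)_{i,j\in S}.
\]

The graph of a function with vanishing Hessian determinant is ruled, and the gradient is constant along the rulings, see Hartman and Nirenberg~\cite{HN}. The proof of our first result is a quantitative form of this mechanism. We follow an approximate ruling until it meets a coordinate hyperplane.

\begin{proposition}\label{prop:hessian}
There is $\kappa_n\in(0,1]$ with the following property. Let $f$ be normalized and let $\eta>0$. Assume that $|D_Sf|\leq\eta$ on $\Delta_{\rho,S}$ for every non-empty $S$. Then $\|f\|_0\lesssim\eta^{\kappa_n}$.
\end{proposition}

\begin{proof}
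We may assume $\eta\leq1$, and we argue by induction on $n$. For $n=1$ we have $|f''|\leq\eta$, so $\kappa_1=1$ works.

Let $n\geq2$, and call the sets $\Delta_\rho\cap\{I_j=0\}$ the \emph{walls}. By induction, $|f|\lesssim\eta^{\kappa_{n-1}}$ on each wall. By interpolation, the first derivatives of $f$ tangent to a wall are $O(\eta^{\kappa_{n-1}/2})$ on that wall. The full Hessian determinant $D$ satisfies $\|D\|_0\leq\eta$ and $\|D\|_3\lesssim1$, so $\|D\|_2\lesssim\eta^{1/3}$. Let $\delta\lesssim\eta^{\kappa_{n-1}/3}$ be a common upper bound for these three quantities.

We use the coordinates $x=I_1+\cdots+I_n$ and $y=(I_2,\ldots,I_n)$. This change of variables has determinant $1$, so it preserves $D$. We have $0\leq x\leq2$ and $|y|\leq2$, as well as
\begin{equation}\label{eq:partials}
\partial_1f=f_x,\qquad\partial_jf=f_x+f_{y_j}\quad(2\leq j\leq n).
\end{equation}
Let $M=\|f\|_0>0$. After changing the sign of $f$, we may assume that $f$ takes the value $M$ on a slice $\{x=x_0\}$, where $x_0>0$. Put $e=M/100$ and $L=C_1e^{-3}$, with a large constant $C_1\geq1$ to be fixed below. We will reach a contradiction from the assumption
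\begin{equation}\label{eq:assumption}
\delta L^{n+3}\leq c_1M,
\end{equation}
where $c_1>0$ is a small constant. This will give $M^{3n+10}\lesssim\delta$, and hence the proposition.

Let $y_0$ maximize $f+e|y|^2$ on the slice $\{x=x_0\}$. The maximum is at least $M$. The boundary of the slice lies in the walls, where the function is at most $\delta+4e<M$. Hence $(x_0,y_0)$ lies on no wall. With $p_0=f_y(x_0,y_0)=-2ey_0$, we get
\begin{equation}\label{eq:start}
f(x_0,y_0)\geq M-4e,\qquad|p_0|\leq4e,\qquad f_{yy}(x_0,y_0)\leq-2e\,\mathrm{Id}.
\end{equation}

Consider any point off the walls at which $f_{yy}$ is invertible. Near it, the equation $f_y(x,y)=p$ has a smooth solution $y=Y(x,p)$. The partial Legendre transform $g(x,p)=f(x,Y)-p\cdot Y$ satisfies
\begin{equation}\label{eq:legendre}
g_p=-Y,\qquad g_{pp}=-f_{yy}^{-1},\qquad g_x=f_x,\qquad g_{xx}=f_{xx}-f_{xy}f_{yy}^{-1}f_{yx}=\frac{D}{\det f_{yy}}.
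\end{equation}
Suppose that $|f_{yy}^{-1}|\leq\Lambda$ at this point, with $\Lambda\geq1$. Then the first derivatives of $Y$ are $O(\Lambda)$, and its second derivatives are $O(\Lambda^3)$. For $0\leq i\leq2$, the derivatives of order $i$ of $D/\det f_{yy}$ with respect to $y$ are $O(\delta\Lambda^{n-1+i})$. By the chain rule,
\begin{equation}\label{eq:gbounds}
|Y_x|\lesssim\Lambda,\qquad|g_{xpp}|\lesssim\Lambda^3,\qquad|g_{xx}|+|g_{xxpp}|\lesssim\delta\Lambda^{n+3}.
\end{equation}

We now follow the solution $y(x)$ of $f_y(x,y)=p_0$, starting from $(x_0,y_0)$ and letting $x$ decrease. Put $Q(x)=-f_{yy}(x,y(x))^{-1}=g_{pp}(x,p_0)$. By~\eqref{eq:start}, and by~\eqref{eq:gbounds} with $\Lambda=1/e$, we have $|Q(x_0)|\leq1/e$ and $|Q'(x_0)|\lesssim e^{-3}$. We fix $C_1$ so that $|Q(x_0)|+2|Q'(x_0)|\leq L/3$.

Let $(x_1,x_0]$ be the maximal interval on which the solution exists, avoids the walls, and has $f_{yy}$ invertible with $|Q|<L$. On this interval, $|Q''|\lesssim\delta L^{n+3}\leq c_1$. So Taylor's formula gives $|Q|\leq L/2$, provided that $c_1$ is small. Since $|y'|\lesssim L$, the curve has a limit point $(x_1,y_1)$, at which $|f_{yy}^{-1}|\leq L/2$. By maximality, this point lies on a wall $\{I_j=0\}$.

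At that point, $|f|\leq\delta$, and $|\partial_if|\leq\delta$ for $i\neq j$. Such an index $i$ exists because $n\geq2$. In view of~\eqref{eq:partials} and~\eqref{eq:start}, the function $\gamma(x)=f(x,y(x))-p_0\cdot y(x)$ therefore satisfies
\[
|\gamma(x_1)|\leq\delta+8e,\qquad|\gamma'(x_1)|=|f_x(x_1,y_1)|\leq\delta+4e.
\]
Moreover, $|\gamma''|=|g_{xx}|\lesssim c_1M$ by~\eqref{eq:gbounds} and~\eqref{eq:assumption}. Hence $\gamma(x_0)\leq16e+O(c_1M)$. On the other hand, \eqref{eq:start} gives $\gamma(x_0)\geq M-12e$. As $e=M/100$, this is absurd for small $c_1$.
\end{proof}

Let us call a map $\varphi\colon B_\rho\to\C^n$ \emph{aperiodic} if $\varphi(0)=0$ and $\{0\}$ is its only periodic orbit contained in $B_\rho$. The next result turns this property into an estimate. The last part of its proof is the usual reduction of the Birkhoff--Lewis problem to a function on a torus, as in~\cite{Moser77,BBV}.

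\begin{proposition}\label{prop:average}
There are $\kappa\in(0,1]$ and $C_0,\lambda_0>0$, depending only on $n$, with the following property. Let $\alpha$ be non-resonant, let $0<\lambda\leq\lambda_0$, and let $0<\mu\leq\lambda^2/K(\lambda^2)$. Let $f$ be normalized, and let $\varphi\colon B_\rho\to\C^n$ be a smooth aperiodic symplectic map such that
\[
\|R^{-1}\varphi-\id-\mu X_{f\circ I}\|_1\leq\lambda\mu.
\]
Then $\|f\|_0\leq C_0\lambda^\kappa$.
\end{proposition}

\begin{proof}
Put $h=f\circ I$. We first claim that for every $v\in[-2,2]^n$, there is a smooth function $V$ on a ball $B_{\rho-O(\lambda)}$ which has no critical point outside the origin and satisfies
\begin{equation}\label{eq:V}
\|V-h-v\cdot I\|_2\lesssim\lambda.
\end{equation}

By the definition of $K$, there is an integer $k\in[\lambda/\mu,\lambda/\mu+K(\lambda^2)]$ such that $k\alpha$ is within $\lambda^2$ of $\lambda v$ in $\T^n$. Then $k\geq1$, and
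\begin{equation}\label{eq:k}
k\mu=\lambda+O(\lambda^2),\qquad R^k=\id+\lambda X_{v\cdot I}+O(\lambda^2).
\end{equation}
Put $\psi_j=R^{-j}\varphi^j$. Since $X_h$ commutes with $R$, we have $\psi_{j+1}=(\id+\mu X_h+e_j)\circ\psi_j$ with $\|e_j\|_1\lesssim\lambda\mu$. Each of these factors is $O(\mu)$-close to the identity in $C^1$. So for $j\leq k$, the map $\psi_j$ sends a ball $B_{\rho-O(\lambda)}$ into $B_\rho$, and $\|\psi_j-\id\|_1\lesssim\lambda$ on that ball. By~\eqref{eq:quadratic}, we have in the $C^1$ norm
\[
\psi_k=\id+\sum_{j<k}(\mu X_h+e_j)\circ\psi_j=\id+k\mu X_h+O(\lambda^2).
\]
Together with~\eqref{eq:k}, this gives $\varphi^k=\id+\lambda X_{h+v\cdot I}+O(\lambda^2)$ in the $C^1$ norm.

Let $W$ be the function associated with $\varphi^k$ by Lemma~\ref{lem:generating}(2), with $W(0)=0$. The change of variable $z\mapsto w$ is $O(\lambda)$-close to the identity in $C^1$, so $V=W/\lambda$ satisfies~\eqref{eq:V}. A non-zero critical point of $V$ would give a non-zero fixed point of $\varphi^k$ whose orbit stays in $B_\rho$. This proves the claim.

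Now fix $S$, and let $d$ be the maximum of $|D_Sf|$ on $\Delta_{\rho,S}$. We will show that $d\lesssim\lambda^{1/4}$. By Proposition~\ref{prop:hessian}, this yields the result with $\kappa=\kappa_n/4$.

Suppose that $\lambda\leq c_2d^4$ for a small constant $c_2>0$. Move a point where the maximum is attained towards the barycenter of $\Delta_{\rho,S}$, by a proportion which is a small multiple of $d$. We obtain $I^0\in\Delta_{\rho,S}$ with
\[
|D_Sf(I^0)|\geq d/2,\qquad I^0_j\gtrsim d\ \ (j\in S),\qquad\rho^2/2-\textstyle\sum_jI_j^0\gtrsim d.
\]
We apply the claim with $v_j=-\partial_jf(I^0)$ for $j\in S$, and $v_j=1-\partial_jf(I^0)$ for $j\notin S$. Near the torus $\{I=I^0\}$, we use the coordinates
\[
t=(\arg z_j)_{j\in S},\qquad\xi=\big((I_j-I_j^0)_{j\in S},(z_j)_{j\notin S}\big),\qquad|\xi|\leq c_3d.
\]
If $c_3$ and then $c_2$ are chosen small enough, this region avoids the origin and lies in the domain of $V$.

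In these coordinates, $h+v\cdot I$ is a function of $\xi$ alone, with bounded third derivatives. It has a critical point at $\xi=0$. Its Hessian $A$ at that point is block diagonal, with blocks $(\partial_i\partial_jf(I^0))_{i,j\in S}$ and $\mathrm{Id}$. Thus $|A^{-1}|\lesssim1/d$. By~\eqref{eq:V}, and since $I_j\gtrsim d$ for $j\in S$, the difference $V-h-v\cdot I$ is $O(\lambda d^{-2})$ in the $C^2$ norm of the coordinates $(t,\xi)$.

For each $t$, the map $\xi\mapsto\xi-A^{-1}V_\xi(t,\xi)$ therefore has derivative $O(c_3+\lambda d^{-3})$, and its value at $0$ is $O(\lambda d^{-3})=O(c_2d)$. So it is a contraction of the ball $\{|\xi|\leq c_3d\}$ into its interior. Its fixed point $\xi(t)$ depends smoothly on $t$ and satisfies $V_\xi(t,\xi(t))=0$. At a maximum of $t\mapsto V(t,\xi(t))$ on the torus, we also have $V_t=0$. We have found a critical point of $V$ outside the origin, which contradicts the claim.
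\end{proof}

\section{Proof of Theorem~\ref{thm:A} and its corollary}\label{sec:A}

\subsection{Proof of Theorem~\ref{thm:A}}

We prove the following more precise statement, which will also serve for Theorem~\ref{thm:E}.

\begin{proposition}\label{prop:KAM}
Let $\alpha$ be Diophantine, let $3/2\leq\rho\leq2$, and let $0<\delta<1/2$. There are an integer $\ell$ and $\varepsilon_0>0$ with the following property. Let $\varphi\colon B_\rho\to\C^n$ be a smooth aperiodic symplectic map with $\varphi(z)=Rz+O(|z|^2)$ and $\|R^{-1}\varphi-\id\|_\ell\leq\varepsilon_0$. Then there is a smooth symplectic embedding $H\colon B_{\rho-\delta}\to B_\rho$ such that $H(0)=0$, $\|H-\id\|_1\leq\delta$ and $\varphi\circ H=H\circ R$.
\end{proposition}

Let us deduce Theorem~\ref{thm:A}. The two alternatives exclude each other, since $R$ has no periodic point besides the origin. If the first one fails, then the symplectic map $\varphi_r(z)=r^{-1}\varphi(rz)$ is aperiodic on $B_2$ for all small $r>0$. It tends to $R$ in $C^\ell$ as $r\to0$, so Proposition~\ref{prop:KAM} applies to it. Undoing the rescaling gives the second alternative.

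We prove Proposition~\ref{prop:KAM} in three steps.
\begin{itemize}
\item Step 1: A change of coordinates reduces the perturbation to its average, up to a quadratic error.
\item Step 2: Proposition~\ref{prop:average} shows that the average is much smaller than the original perturbation.
\item Step 3: We iterate, and we check convergence in every $C^s$ norm.
\end{itemize}
With $b,\nu$ as in Lemma~\ref{lem:diophantine} and $\kappa$ as in Proposition~\ref{prop:average}, we set
\[
a=b+9,\qquad\sigma=\frac1{4+4\nu},\qquad\theta=\frac{\sigma\kappa}4,\qquad\beta=\frac\theta{2a},
\]
and we fix an integer $\ell$ with $\beta(\ell-2)\geq3$. Note that $\sigma\leq1/4$ and $\theta\leq1/16$.

We say that $\varphi$ has property $(P_{\rho,\varepsilon})$ if it is a smooth aperiodic symplectic map on $B_\rho$ of the form $R\circ(\id+u)$, where
\[
u=O(|z|^2),\qquad\|u\|_1\leq\varepsilon,\qquad\|u\|_\ell\leq\varepsilon^{-1}.
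\]
In Steps 1 and 2, we assume this property, with $1\leq\rho-\varepsilon^{1/2}\leq\rho\leq2$ and with $\varepsilon$ small in terms of $n$ and the Diophantine constants.

\medskip\noindent\emph{Step 1}: Put $N=\varepsilon^{-\beta}$. Then $N^a=\varepsilon^{-\theta/2}$ and $N^{2-\ell}\|u\|_\ell\leq\varepsilon^2$. By~\eqref{eq:smoothing}, we have $\|u\|_2\lesssim N\varepsilon$. Let $F$ be given by Lemma~\ref{lem:generating}(1), so that $\|u-X_F\|_1\lesssim N\varepsilon^2$.

Let $\widetilde F$ be the difference between $S_NF$ and its Taylor polynomial of degree $2$ at the origin. This polynomial is bounded by a multiple of $\|S_NF\|_2$. Since $F=O(|z|^3)$, it is also bounded by a multiple of $\|F-S_NF\|_2$. Therefore $\widetilde F=O(|z|^3)$, and
\[
\|F-\widetilde F\|_2\lesssim\varepsilon^2,\qquad\|\widetilde F\|_{s+a}\lesssim N^a\|u\|_s\quad(s\geq1).
\]
By Lemma~\ref{lem:diophantine}(1), there is $G=O(|z|^3)$ such that
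\begin{equation}\label{eq:G}
G\circ R-G=\widetilde F-\langle\widetilde F\rangle,\qquad\|X_G\|_{s+1}\lesssim N^a\|u\|_s\quad(s\geq1).
\end{equation}
In particular, $\|X_G\|_2\lesssim\varepsilon^{1-\theta/2}$.

Let $g$ be the time-one map of $X_G$. The maps $g^{\pm1}$ and $\id+u$ move points by much less than $\varepsilon^{1/2}$. Hence $\varphi'=g^{-1}\circ\varphi\circ g$ is defined on $B_{\rho'}$, where $\rho'=\rho-\varepsilon^{1/2}$. It is symplectic and aperiodic. Write $\varphi'=R\circ(\id+u')$, so that $u'=O(|z|^2)$ and
\[
\id+u'=(R^{-1}g^{-1}R)\circ(\id+u)\circ g.
\]
The first factor on the right is the time-one map of $-X_{G\circ R}$. By~\eqref{eq:quadratic}, we have $u'=-X_{G\circ R}+u+X_G+O(\varepsilon^{2-\theta})$ in the $C^1$ norm. Using~\eqref{eq:G}, we obtain
\begin{equation}\label{eq:low}
\|u'-X_{\langle\widetilde F\rangle}\|_1\lesssim\varepsilon^{2-\theta}.
\end{equation}
For the higher norms, \eqref{eq:tame} and~\eqref{eq:G} give
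\begin{equation}\label{eq:high}
\|u'\|_s+\|g-\id\|_s\lesssim\varepsilon^{-\theta/2}\|u\|_s\quad(s\geq1).
\end{equation}

\medskip\noindent\emph{Step 2}: We have $\|\widetilde F\|_{10}\lesssim\varepsilon^{1-\theta/2}$ and $\langle\widetilde F\rangle=O(|z|^3)$. By Lemma~\ref{lem:whitney}, we can write
\[
\langle\widetilde F\rangle=\mu\,f\circ I\quad\text{on }B_{\rho'},\qquad\mu=C\varepsilon^{1-\theta/2},
\]
where $C\geq1$ is a constant and $f$ is normalized.

Put $\lambda=\varepsilon^\sigma$, and let us check the assumptions of Proposition~\ref{prop:average} for $\varphi'$. By Lemma~\ref{lem:diophantine}(2), we have $\lambda^2/K(\lambda^2)\gtrsim\lambda^{2+2\nu}=\varepsilon^{1/2}$, so $\mu\leq\lambda^2/K(\lambda^2)$ for small $\varepsilon$. Moreover, $\lambda\mu\geq\varepsilon^{5/4}$, which exceeds the left-hand side of~\eqref{eq:low} for small $\varepsilon$.

We conclude that $\|f\|_0\lesssim\lambda^\kappa$. Since $\|f\|_4\leq1$, interpolation yields $\|f\|_2\lesssim\lambda^{\kappa/2}=\varepsilon^{2\theta}$. By~\eqref{eq:low} and~\eqref{eq:high},
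\[
\|u'\|_1\lesssim\mu\varepsilon^{2\theta}+\varepsilon^{2-\theta}\lesssim\varepsilon^{1+3\theta/2},\qquad\|u'\|_\ell\lesssim\varepsilon^{-1-\theta/2}.
\]
For small $\varepsilon$, the map $\varphi'$ thus has property $(P_{\rho',\varepsilon^{1+\theta}})$.

\medskip\noindent\emph{Step 3}: Put $\rho_0=\rho$, $\varepsilon_{j+1}=\varepsilon_j^{1+\theta}$ and $\rho_{j+1}=\rho_j-\varepsilon_j^{1/2}$. We choose $\varepsilon_0$ so small that Steps 1 and 2 apply for all $\varepsilon\leq\varepsilon_0$, and that $\sum_j\varepsilon_j^{1/2}\leq\delta/4$. Starting from $\varphi_0=\varphi$, we obtain maps $\varphi_j=R\circ(\id+u_j)$ with property $(P_{\rho_j,\varepsilon_j})$, and symplectic maps $g_j$ with
\[
\varphi_{j+1}=g_j^{-1}\circ\varphi_j\circ g_j,\qquad\|g_j-\id\|_1\leq\varepsilon_j^{1/2}.
\]

Fix $s\geq1$. We have $\prod_{i<j}\varepsilon_i^{-\theta/2}=(\varepsilon_0/\varepsilon_j)^{1/2}$. So~\eqref{eq:high} gives $\|u_j\|_{4s}\leq C_s^j\varepsilon_j^{-1/2}\|u_0\|_{4s}$ for some constant $C_s$. As $\varepsilon_j$ decays doubly exponentially, we have $\|u_j\|_{4s}\leq\varepsilon_j^{-1}$ for large $j$. By interpolation and~\eqref{eq:high}, it follows that for large $j$,
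\[
\|u_j\|_s\lesssim\varepsilon_j^{3/4}\varepsilon_j^{-1/4}=\varepsilon_j^{1/2},\qquad\|g_j-\id\|_s\leq\varepsilon_j^{1/4}.
\]

The map $H_j=g_0\circ\cdots\circ g_{j-1}$ is defined on $B_{\rho_j}$ and satisfies $\|H_j-\id\|_1\leq\delta$. By~\eqref{eq:tame}, each of its $C^s$ norms grows at most exponentially in $j$. Hence the norms $\|H_{j+1}-H_j\|_s\lesssim\|H_j\|_{s+1}\|g_j-\id\|_s$ are summable. Thus $H_j$ converges in the $C^\infty$ topology on $B_{\rho-\delta/2}$ to a symplectic embedding $H$ which fixes the origin. Letting $j\to\infty$ in the identity $\varphi\circ H_j=H_j\circ\varphi_j$ on $B_{\rho-\delta}$, we get $\varphi\circ H=H\circ R$. This proves Proposition~\ref{prop:KAM}, and hence Theorem~\ref{thm:A}.\qed

\subsection{Proof of Corollary~\ref{cor:B}}

Consider the first return map of the given orbit, taken on a small transversal in the case of a flow. It is symplectic. Since the system has finitely many periodic orbits, its fixed point is not a limit of periodic orbits. By Theorem~\ref{thm:A}, it is smoothly conjugate to $R$ on a small ball, and this ball is filled by the invariant tori $\{I=\text{constant}\}$. Two disjoint open spherical shells in the ball sweep out two disjoint, non-empty, invariant open sets. This excludes both transitivity and ergodicity.\qed

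\subsection{Optimality of the Diophantine condition}

The following construction is an elementary instance of the conjugation method of~\cite{AK}.

\begin{proposition}\label{prop:optimal}
Let $\alpha$ be non-resonant but not Diophantine. There is a smooth symplectic diffeomorphism $\varphi$ of $\C^n$, tangent to $R$ to infinite order at the origin, which has no other periodic point and is not smoothly linearizable near the origin.
\end{proposition}

\begin{proof}
For $j\geq1$, choose a torus $L_j=\{I=I^j\}$ in the shell $U_j=\{2^{-j-1}<|z|<2^{-j}\}$, with all coordinates of $I^j$ positive. Let $\chi_j$ be a smooth function of the actions which equals $1$ near $L_j$ and has compact support in $U_j\cap\{z_1\cdots z_n\neq0\}$. Write $t=(\arg z_1,\ldots,\arg z_n)$. For $m\in\Z^n\setminus\{0\}$, let $g_{j,m}$ be the time-one map of the Hamiltonian
\[
G_{j,m}=|m|^{-4}\chi_j\cos(m\cdot t).
\]

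Fix $j$. The $C^2$ norm of $G_{j,m}$ tends to $0$ as $|m|\to\infty$, and each higher norm grows polynomially in $|m|$. Each norm of $G_{j,m}\circ R-G_{j,m}$ is at most $|e^{\irm m\cdot\alpha}-1|$ times a polynomial in $|m|$. By Gronwall's inequality and~\eqref{eq:tame}, the same is true of $R^{-1}g_{j,m}R-g_{j,m}$, and hence of $g_{j,m}Rg_{j,m}^{-1}-R$. As $\alpha$ is not Diophantine, we can choose $m_j$, with $|m_j|\geq j$ as large as we wish, such that $g_j=g_{j,m_j}$ satisfies $\|g_jRg_j^{-1}-R\|_j\leq2^{-j}$.

Define $\varphi$ to be $g_jRg_j^{-1}$ on $U_j$, and $R$ outside these shells. It is a smooth symplectic diffeomorphism, tangent to $R$ to infinite order at the origin. It has no other periodic point, since it is conjugate to $R$ on each shell.

Suppose that $\varphi=HRH^{-1}$ near the origin for a smooth local diffeomorphism $H$. Let $z^j$ be the point of $L_j$ with $t=0$, where $j$ is large. The identity
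\[
g_j(R_tz^j)=H\big(R_tH^{-1}(g_jz^j)\big)
\]
holds for $t\in\Z\alpha$, and hence for all $t\in\T^n$. The derivatives of order at most $4$ of the right-hand side with respect to $t$ are bounded independently of $j$. But for $|m_j|$ large, $I(g_j(R_tz^j))=I^j+|m_j|^{-4}\sin(m_j\cdot t)\,m_j$, whose fourth derivatives are of order $|m_j|$. This is a contradiction.
\end{proof}

\section{Non-resonant angles and the projective case}\label{sec:rest}

\subsection{Proof of Theorem~\ref{thm:C}}

We work in the coordinates of~\eqref{eq:BNF}, and we consider $\varphi_r(z)=r^{-1}\varphi(rz)$ on $B_1$. The function $f=P/\|P\|_5$ is normalized on $\Delta_1$. With $\mu=r^{2m-2}\|P\|_5$, we have
\[
\|R^{-1}\varphi_r-\id-\mu X_{f\circ I}\|_1\leq C_\varphi\,r\mu,
\]
where $C_\varphi$ does not depend on $r$. Fix $\lambda\leq\lambda_0$ so small that $C_0\lambda^\kappa<\|f\|_0$. The number $K(\lambda^2)$ is finite because $\alpha$ is non-resonant. For all small $r$, we thus have $C_\varphi r\leq\lambda$ and $\mu\leq\lambda^2/K(\lambda^2)$. By Proposition~\ref{prop:average}, the map $\varphi_r$ is not aperiodic. In other words, $B_r$ contains a periodic orbit of $\varphi$ other than $\{0\}$.\qed

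\subsection{Proof of Corollary~\ref{cor:D}}

We use the following theorem of R\"ussmann~\cite{Russmann}, in the form given by Raissy~\cite{Raissy}. A formally linearizable germ of biholomorphism with diagonalizable linear part is holomorphically linearizable, provided that its \emph{non-zero} small divisors satisfy the Brjuno condition.

Suppose that the origin is not a limit of periodic orbits. By Theorem~\ref{thm:C}, the map $\varphi$ is formally linearizable. Its complexification has eigenvalues $e^{\pm\irm\alpha_j}$. The non-zero small divisors of order at most $N$ have modulus $|e^{\irm m\cdot\alpha}-1|$ with $0<|m|\leq N+1$, so the theorem applies. It follows that the averages $\frac1k\sum_{j<k}R^{-j}\varphi^j$ converge uniformly on a complex neighborhood of the origin. Their limit is real on real points, is tangent to the identity, and conjugates $\varphi$ to $R$.\qed

\subsection{Proof of Theorem~\ref{thm:E}}

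We view $\CP^n$ as the symplectic quotient of the sphere of radius $2$ in $\C^{n+1}$. For $0\leq i\leq n$, inserting $\sqrt{4-|z|^2}$ as the $i$-th homogeneous coordinate defines a symplectic chart $\iota_i$ on the open ball of radius $2$. In this chart, $\mathcal R_t$ becomes $R_{A_it}$ for some $A_i\in\mathrm{GL}_n(\Z)$, and the vector $A_i\alpha$ is Diophantine. The sets $\iota_i(B_{\rho_*})$, where $\rho_*=2\sqrt{n/(n+1)}$, cover $\CP^n$. Fix $\delta>0$ with $2-5\delta>\rho_*$.

Let $\varphi$ be as in the statement, and let $x_i$ be its fixed point near $\iota_i(0)$. The differential $D\varphi(x_i)$ is close to $R_{A_i\alpha}$ and has the same eigenvalues, all of which are simple. So after an affine symplectic change of the chart $\iota_i$, close to the identity, we have $\varphi(z)=R_{A_i\alpha}z+O(|z|^2)$. The points $x_0,\ldots,x_n$ are the only periodic points of $\varphi$, so this map is aperiodic on $B_{2-\delta}$.

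If $\mathcal U$ is small enough, Proposition~\ref{prop:KAM} provides symplectic embeddings $H_i$ of the open ball of radius $2-2\delta$ into $\CP^n$, such that $\varphi\circ H_i=H_i\circ R_{A_i\alpha}$. The image $U_i$ of $H_i$ contains $\iota_i(B_{\rho_*})$. We let $\T^n$ act on $U_i$ by
\[
t\cdot x=H_i\big(R_{A_it}H_i^{-1}(x)\big).
\]
For $t=k\alpha$, the right-hand side is $\varphi^k(x)$, which does not depend on $i$. By density, these formulas agree on the overlaps for all $t$. They define an effective smooth symplectic action of $\T^n$ on $\CP^n$, in which $\alpha$ acts by $\varphi$. This action is Hamiltonian, since $\CP^n$ is simply connected.

Its fixed points are $x_0,\ldots,x_n$, and its weights at these points are those of the standard action. Its moment polytope is therefore a simplex with the same edge directions as the standard one. The two simplices also have the same volume, which is determined by the symplectic volume of $\CP^n$. Hence they coincide up to translation. By Delzant's theorem~\cite{Delzant}, two closed toric symplectic manifolds with the same moment polytope are equivariantly symplectomorphic. The resulting symplectic diffeomorphism conjugates $\varphi$ to $\mathcal R_\alpha$.\qed

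\end{document}
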